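# Lie's third theorem for Hausdorff groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask which Lie algebroids integrate to Hausdorff Lie groupoids. For smooth algebroids there is no complete obstruction theory: the property is not Borel, even in rank 6 over the circle. For real-analytic algebroids and groupoids, a single linear obstruction is necessary and sufficient, and Lie's first and second theorems also hold. Del Hoyo and López Garcia conjectured that a Poisson manifold with a Hausdorff complete symplectic realization has a Hausdorff symplectic groupoid. We prove this for analytic realizations with connected fibres. In the smooth category we disprove it and give a corrected criterion. We also construct a Poisson manifold with a Hausdorff integration but no Hausdorff symplectic groupoid.

## 1. Introduction

Manifolds are second countable, and they are Hausdorff except possibly for the arrow spaces of groupoids. "Analytic" always means real-analytic.

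### What was known

Crainic and Fernandes found the complete obstructions to integrating a Lie algebroid [CF1]. They also proved that a Poisson manifold is integrable if and only if it has a complete symplectic realization [CF2, Thm. 8]. Both theorems allow non-Hausdorff spaces.

Hausdorffness is a real restriction. Douady and Lazard [DL] gave a smooth bundle of Lie algebras with no Hausdorff integration, and Coppersmith [Co] gave an analytic one. There are criteria for the *source-simply connected* integration to be Hausdorff [CF3, Thm. 3], [dHL, Cor. 4.3]. Gualtieri and Li [GL] classified the Hausdorff integrations of proper log symplectic manifolds.

The general theory was taken up by del Hoyo and López Garcia [dHL]. They proved that each Hausdorff integration is covered by a maximal one, which is unique for foliations. They also proved a Hausdorff version of Lie's second theorem under a holonomy hypothesis. They left three problems:

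1. Decide whether a Lie algebroid has a Hausdorff integration.
2. Decide whether the maximal Hausdorff integration is unique in general.
3. Prove the conjecture that a Hausdorff complete symplectic realization yields a Hausdorff symplectic groupoid.

### What is new

A *tree* is a set of finite sequences of natural numbers that is closed under taking initial segments. The trees form a compact metrizable space. Let $\mathcal L$ be the Polish space of Lie algebroid structures on $S^1\times\mathbb R^6\to S^1$, with the $C^\infty$ topology.

**Theorem A.** *There is a continuous map $T\mapsto A_T$ from trees to $\mathcal L$ such that every $A_T$ is integrable and the following are equivalent:*

1. *$T$ has an infinite branch;*
2. *$A_T$ has a Hausdorff integration;*
3. *the linear Poisson manifold $A_T^*$ has a Hausdorff integration;*
4. *$A_T^*$ has a Hausdorff symplectic groupoid.*

*Moreover, for every $G_\delta$ set $P\subset(0,1)$ there is an algebroid in $\mathcal L$ whose maximal Hausdorff integrations are parametrized by $P$.*

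The set of trees with no infinite branch is not $\Sigma^1_1$, that is, not the projection of a Borel set [Ke, §27.A]. This gives the following.

**Corollary.** *Hausdorff integrability is not a Borel condition on $\mathcal L$. There is no Polish space $W$ with a Borel set $R\subset\mathcal L\times W$ such that $A$ has no Hausdorff integration exactly when $(A,w)\in R$ for some $w\in W$.*

The Crainic–Fernandes theorem has the excluded form, since non-integrability is witnessed by a sequence of $A$-homotopies. So it has no smooth Hausdorff analogue. Using non-Borelness to rule out a type of solution follows Foreman, Rudolph and Weiss [FRW].

The analytic category behaves differently. For an analytic algebroid $A\to M$, let $\mathcal O(A)$ be the algebra of homotopy-invariant functions of $A$-paths that are analytic on analytic families of paths (see §4). In the isotropy Lie algebra $\mathfrak g_x$ define the linear subspace
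$$\mathfrak o_x(A)=\Big\{v\in\mathfrak g_x:\ \tfrac{d}{d\tau}\Big|_{0}F(\exp\tau v)=0\ \text{ for all }F\in\mathcal O(A)\Big\},$$
where $\exp v$ is the class of the constant path $v$. This definition does not assume that $A$ is integrable.

**Theorem B.** *An analytic Lie algebroid $A$ integrates to a Hausdorff analytic groupoid if and only if $\mathfrak o_x(A)=0$ for all $x$. In that case it has a source-connected Hausdorff analytic integration $\mathcal H(A)$ with the following universal property. For every Hausdorff analytic groupoid $H$, every analytic morphism $A\to\operatorname{Lie}(H)$ integrates uniquely to a morphism $\mathcal H(A)\to H$.*

The *orthogonal foliation* of a symplectic realization $\mu:(S,\omega)\to M$ is $(\ker d\mu)^\omega$.

**Theorem C.** *Let $M$ be a Poisson manifold.*

1. *$M$ has a Hausdorff symplectic groupoid if and only if it has a Hausdorff complete symplectic realization with connected fibres whose orthogonal foliation has a Hausdorff integration.*
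2. *If $M$ is analytic, the following are equivalent:*
   - *(a) $\mathfrak o_x(T^*M)=0$ for all $x$;*
   - *(b) $M$ has a Hausdorff analytic integration;*
   - *(c) $M$ has a Hausdorff analytic symplectic groupoid;*
   - *(d) $M$ has a Hausdorff complete analytic symplectic realization with connected fibres.*

**Theorem D.** *In the smooth category:*

1. *there is a Poisson 5-manifold with a Hausdorff complete symplectic realization with connected fibres, but with no Hausdorff integration;*
2. *there is a regular Poisson 4-manifold with a Hausdorff integration, but with no Hausdorff complete symplectic realization, and hence no Hausdorff symplectic groupoid.*

Part 1 disproves the conjecture. Part 2 shows that Theorem 7.6 and Corollary 7.7 of [dHL], which exclude such an example, are false as stated. The proof there tests the holonomy of a foliation only along the fibres of a projection, and these fibres are not full transversals. Theorem C(2) recovers their conclusions in the analytic category.

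## 2. Results we use

We write $s,t$ for source and target. The product $gh$ is defined when $s(g)=t(h)$.

**(T1) Integrability** [CF1]. Let $\mathcal G(A)$ be the groupoid of $A$-paths modulo $A$-homotopy. Then $A$ is integrable if and only if some neighbourhood of the zero section contains no nonzero $v$, central in some $\mathfrak g_x$, with $\exp v=1_x$. In that case $\mathcal G(A)$ is the source-simply connected integration. Every morphism $A\to\operatorname{Lie}(H)$ induces a morphism $\mathcal G(A)\to H$, which is smooth if $A$ is integrable. Bundles of Lie algebras are always integrable [DL].

**(T2) Kernels** [GL], [dHL, Prop. 2.5]. A *kernel* is a wide normal subgroupoid $K\subset\mathcal G(A)$ on which $s=t$, and which is an embedded submanifold with $s:K\to M$ a local diffeomorphism. The source-connected integrations of $A$ are the quotients $\mathcal G(A)/K$. Such a quotient is Hausdorff exactly when $K$ is closed. A Hausdorff integration is *maximal* if it comes from a minimal closed kernel.

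**(T3) Cotangent groupoids** [CDW]. If $G$ integrates $A$, then $T^*G\rightrightarrows A^*$ is a symplectic groupoid for the linear Poisson structure. It is Hausdorff, or source-simply connected, if $G$ is. The projection to $G$ and the zero section $g\mapsto0_g$ are morphisms. A covector has source and target zero exactly when it annihilates $\ker ds+\ker dt$.

**(T4) Realizations** [CF2], [CFM]. A symplectic realization is a surjective Poisson submersion $\mu:(S,\omega)\to M$. It is *complete* if $X_{h\circ\mu}$ is complete whenever $X_h$ is. The target map of a symplectic groupoid is a complete realization, and its orthogonal foliation is $\ker ds$.

If $T^*M$ is integrable, then $\Sigma=\mathcal G(T^*M)$ has a canonical multiplicative symplectic form $\Omega$. If $\mu$ is a complete realization, then $T^*M$ is integrable and $\Sigma$ acts on $S$ along $\mu$. The action map satisfies
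$$\mathrm{act}^*\omega=\mathrm{pr}_1^*\Omega+\mathrm{pr}_2^*\omega\quad\text{on }\Sigma\times_MS.\tag{2.1}$$
The action groupoid $\Sigma\ltimes S$ is the monodromy groupoid of the orthogonal foliation.

**(T5) Grauert's theorem** [Gr]. Every Hausdorff analytic manifold embeds analytically in a Euclidean space.

## 3. The smooth category: proof of Theorem A

We build an algebroid for which every closed kernel must choose a real number $x$. This choice forces countably many lattices into the kernel. The lattices must escape to infinity at certain points of the circle, and that imposes a prescribed $G_\delta$ condition on $x$. The basic ingredient is the classical contraction of $\mathfrak{su}(2)$ to the Lie algebra $\mathfrak e(2)$ of plane motions (compare [DL]).

### 3.1 The construction

**Constants.** Indices are pairs $i=(n,j)$ of positive integers. The construction depends on a parameter $p=(p_i)$ with $|p_{n,j}|\le j$. For $x\in\mathbb R$ define vectors and a subgroup of $\mathbb R^2$:
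$$a_i(x)=(B_i-x,\sqrt2),\qquad w_i(x)=(j(p_i-x),\,n),\qquad \Delta_i(x)=\mathbb Za_i(x)+\mathbb Zw_i(x).$$
Fix the constant $B_i$, independently of $p$, so large that
$$\operatorname{dist}\big(a_i(x),\mathbb Rw_i(x)\big)\ge n+j\qquad\text{for all }x\in[0,1].\tag{3.1}$$
Put $c_i^1=a_i(0)$ and $c_i^2=w_i(0)-(j-1)a_i(0)$. Then
$$c_i^1-(x,0)=a_i(x),\qquad c_i^2-(x,0)=w_i(x)-(j-1)a_i(x),\tag{3.2}$$
so these two vectors generate $\Delta_i(x)$.

**Intervals.** Let $S^1=\mathbb R/4\mathbb Z$, with coordinate $z\in[-2,2]$. Put $J=(-2,-1)$ and $z_n=1-2^{-n}$. For each $n\geq1$ choose points
$$z_{n-1}=z_{n,0}<z_{n,1}<\cdots\longrightarrow z_n,$$
and set $I_{n,j}=(z_{n,j-1},z_{n,j})$. Choose open intervals $J_i^1,J_i^2$ whose closures are disjoint and lie in $I_i$.

Let $Z$ consist of the point $1$ and the endpoints of $J$, of all $I_i$ and of all $J_i^k$. This set is closed and countable. Immediately to the right of every point there is an open interval disjoint from $Z$.

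**Functions.** Choose the following.

- A smooth $g\ge0$ that vanishes exactly on $\overline J$ and equals $1$ on $[0,1]$.
- A smooth $u\ge1$ on $(S^1\setminus[0,1])\cup\bigcup I_i$. It equals $1$ outside $[0,1]$ and on every $J_i^k$, and it tends to $\infty$ at both ends of every $I_i$.
- A smooth $f\ge0$ that is positive exactly on $J\cup\bigcup J_i^k$.

Define $c:S^1\to\mathbb R^2$ by $c=c_i^k$ on $J_i^k$ and $c=0$ elsewhere. We take $f$ to be a sum of bump functions, one for each interval. We make them so small that the series for $f$ and $fc$ converge in $C^\infty$, uniformly in $p$.

On $S^1\setminus Z$ the functions $f'/f$, $g'/g$ and $u'/u$ are smooth, if the first two are read as $0$ where the denominator vanishes. Let $(\chi_m)$ be a partition of unity on $S^1\setminus Z$ with compact supports. Put $\xi=\sum\epsilon_m\chi_m$ with $\epsilon_m>0$. If the $\epsilon_m$ decrease fast enough, then
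$$\xi,\qquad \lambda=\xi f'/(2f),\qquad \mu_1=\xi g'/g,\qquad \mu_2=\xi u'/u$$
are smooth on $S^1$ when extended by zero. The zero set of $\xi$ is $Z$.

**Brackets.** Let $\mathfrak L$ be the bundle of Lie algebras over $S^1$ with frame $X,Y,H,E_1,E_2$, where $E_1,E_2$ are central and
$$[H,X]=4\pi Y,\qquad [H,Y]=-4\pi X,\qquad [X,Y]=f\,(H-c).$$
Here $\mathbb R^2$ is identified with the span of $E_1,E_2$. Define an operator $D$ on sections, with symbol $\xi\partial_z$, by
$$DX=\lambda X,\qquad DY=\lambda Y,\qquad DH=0,\qquad DE_k=-\mu_kE_k .$$
We have $2\lambda f=\xi f'$. Also $Dc=0$ on $\{f>0\}$, because $c=0$ on $J$, while on $J_i^k$ the vector $c$ is constant and $\mu_1=\mu_2=0$. Hence $D$ is a derivation of the bracket.

So $A_p=\mathbb RD\ltimes\mathfrak L$ is a Lie algebroid of rank 6, with anchor $\rho(D)=\xi\partial_z$ and $\rho(\mathfrak L)=0$. The map $p\mapsto A_p\in\mathcal L$ is continuous for the product topology.

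Let $L=\mathcal G(\mathfrak L)$, a bundle of simply connected groups. The derivation $D$ generates a flow of automorphisms of $\mathfrak L$, and hence of $L$. The semidirect product $\mathbb R\ltimes L$ integrates $A_p$ (see [MM]). Its source fibres $\mathbb R\times L_z$ are simply connected, so $\mathcal G(A_p)=\mathbb R\ltimes L$.

### 3.2 The closed kernels

Let $\Gamma=\frac12\mathbb Z\times\mathbb R^2$. Call a smooth local section $(m,v)$ of $\Gamma\times S^1$ *flat* if $Dv=0$. On each component of $(-1,2)\setminus Z$, the flat sections are
$$\big(m,(a\,g,\ b\,u)\big),\qquad m,a,b\text{ constant}.\tag{3.3}$$

Let $O\subset S^1$ be open and invariant under the flow of $\xi\partial_z$. Call $\Lambda\subset\Gamma\times O$ *admissible* if:

- (a) it is a closed embedded submanifold, and $\Lambda\to O$ is a local diffeomorphism;
- (b) each fibre $\Lambda_z$ is a subgroup, and it contains $(1,c(z))$ when $f(z)>0$;
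- (c) its local sections are flat.

**Lemma 3.1.** *The closed kernels for $A_p|_O$ correspond bijectively, preserving inclusion, to the admissible subsets of $\Gamma\times O$.*

*Proof.* Let $C\subset L$ be the union of the centres of the groups $L_z$. It is the kernel of $\mathrm{Ad}$, so it is closed. Define
$$\varepsilon:\Gamma\times S^1\to L,\qquad\varepsilon(m,v,z)=\exp_z(mH-v).$$

If $f(z)=0$, then $L_z=\widetilde{E}(2)\times\mathbb R^2$, and $\varepsilon_z$ is an isomorphism onto the centre. If $f(z)>0$, then $X,Y,H-c$ span $\mathfrak{su}(2)$, so $L_z=SU(2)\times\mathbb R^2$ and $\exp(m(H-c))=(-1)^{2m}$. In this case $\varepsilon_z$ maps onto the centre with kernel $\mathbb Z(1,c(z))$.

Near a unit, $\exp$ is a chart of $L$. For small $w$ we have $\mathrm{Ad}_{\exp w}=1$ exactly when $\mathrm{ad}_w=0$, that is, when $w\in\mathbb R^2$. Translating by the sections $z\mapsto\varepsilon(m,v,z)$, we see that $C$ is an embedded submanifold and that $\varepsilon$ is a surjective local diffeomorphism onto $C$.

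Let $K$ be a closed kernel. Over $z\notin Z$ the isotropy group of $\mathbb R\ltimes L$ is $L_z$. Since $Z$ is nowhere dense and $K$ is a union of local sections, $K\subset L$. Each $K_z$ is discrete and normal in the connected group $L_z$, so $K\subset C$. A bundle of subgroups of $C$ is normal in $\mathbb R\ltimes L$ exactly when it is invariant under the flow. For a closed submanifold, invariance means tangency to the generator of the flow, and this is condition (c). Therefore $K\mapsto\varepsilon^{-1}(K)$ is the required bijection. ∎

For $x\in\mathbb R$ let $\kappa_x=(1,(xg,0))$. This is a flat section over all of $S^1$. For $z\in I_i$ put $\delta_z(v_1,v_2)=(v_1,u(z)v_2)$. Define $\Lambda^x\subset\Gamma\times S^1$ by
$$\Lambda^x_z=\begin{cases}\mathbb Z\kappa_x(z)+\{0\}\times\delta_z\Delta_i(x)&\text{if }z\in I_i,\\ \mathbb Z\kappa_x(z)&\text{if }z\notin\bigcup I_i.\end{cases}$$
Call $x$ *good* if, for every $n$,
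$$j\,|p_{n,j}-x|\longrightarrow\infty\quad\text{as }j\to\infty .$$

**Lemma 3.2.** *Every admissible $\Lambda\subset\Gamma\times S^1$ contains $\Lambda^x$ for some good $x$.*

*Proof.* *Step 1: continuation.* Let $\sigma$ be a flat section over an interval $I\subset(-1,2)$, with $\sigma(z_*)\in\Lambda$. We claim that $\sigma(z)\in\Lambda$ for all $z\ge z_*$ in $I$.

The set of $z$ with $\sigma(z)\in\Lambda$ is closed in $I$. Let $z'$ belong to it, and let $\sigma'$ be the local section of $\Lambda$ through $\sigma(z')$. Immediately to the right of $z'$, the difference $\sigma-\sigma'$ has the form $(0,(ag,bu))$, and it tends to zero at $z'$. Since $g(z')>0$ and $u\ge1$, we get $a=b=0$. So the set contains a right neighbourhood of $z'$, and the claim follows.

If $I=I_i$, the same argument also works to the left, because $Z\cap I_i$ is finite.

*Step 2: the choice of $x$.* By (b) and closedness, $(1,0)\in\Lambda_z$ for all $z\in\overline J$. Consider the local section of $\Lambda$ through this point at $z=-1$. By (3.3), just to the right of $-1$ it equals $(1,(xg,b))$ for some constants $x$ and $b$. Continuity gives $b=0$. By Step 1, $\kappa_x$ lies in $\Lambda$ over the whole circle.

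Subtract $\kappa_x$ from $(1,c_i^k)$ over $J_i^k$, and apply Step 1 on $I_i$. This shows that the flat sections $z\mapsto\big(0,\delta_z(c_i^k-(x,0))\big)$ lie in $\Lambda$ over $I_i$. By (3.2), $\Lambda^x\subset\Lambda$.

*Step 3: $x$ is good.* Suppose not. Then for some $n$ a subsequence of $(w_{n,j}(x))_j$ converges to a vector $(y,n)$. We have $(0,w_{n,j}(x))\in\Lambda_z$ for $z\in J^1_{n,j}$, so closedness gives $(0,(y,n))\in\Lambda_{z_n}$.

Let $(0,v)$ be the local section of $\Lambda$ through this point. Near $z_n$, the function $v_2$ is bounded and nowhere zero. But for large $j$, on the last component of $I_{n,j}\setminus Z$, formula (3.3) gives $v_2=bu$ with $b\ne0$. This function is unbounded, a contradiction. ∎

**Lemma 3.3.** *If $x\in[0,1]$ is good, then $\Lambda^x$ is admissible.*

*Proof.* Condition (b) follows from (3.2), and $\Lambda^x$ is a union of flat sections. It remains to prove (a). The diffeomorphism $(m,v)\mapsto(m,v-m(xg,0))$ carries $\Lambda^x$ to $\mathbb Z\times\big((\{0\}\times S^1)\cup\Delta^\times\big)$, where
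$$\Delta^\times=\{(\delta_zv,z):\ z\in I_i,\ 0\neq v\in\Delta_i(x),\ i\text{ arbitrary}\}.$$
By (3.1), each $\Delta_i(x)$ is a lattice. So $\Delta^\times$ is an embedded submanifold that projects to $S^1$ by a local diffeomorphism. It suffices to show that $\Delta^\times$ is closed in $\mathbb R^2\times S^1$.

By (3.1), every nonzero $v\in\Delta_i(x)$ satisfies
$$|\delta_zv|\ge|v|\ge\min\big(n+j,\ |w_i(x)|\big).$$
We have $|w_i(x)|\ge\max(n,\,j|p_i-x|)$, and $x$ is good. Hence the right side is below any given bound for only finitely many $i$.

A convergent sequence in $\Delta^\times$ therefore has a subsequence $(\delta_{\zeta_l}v,\zeta_l)$ with $i$ and $v$ fixed. Since $\sqrt2$ is irrational, $v_2\ne0$. So $u(\zeta_l)$ is bounded, and the limit of $\zeta_l$ lies in $I_i$. Thus the limit of the sequence lies in $\Delta^\times$. ∎

### 3.3 End of the proof

**Prescribing the good set.** Since $\sum1/j=\infty$, there are numbers $q_j$ with $|q_j|\le j$ such that every real number lies in infinitely many of the intervals $Q_j=[q_j-1/j,\,q_j+1/j]$. Indeed, use successive blocks of indices to cover $[-1,1]$, $[-2,2]$, and so on.

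Let $P=\bigcap_nU_n$, with $U_n\subset(0,1)$ open. Set
$$p_{n,j}=0\ \text{ if }Q_j\subset U_n,\qquad p_{n,j}=q_j\ \text{ otherwise.}$$
If $x\in U_n$, then $|p_{n,j}-x|\ge\operatorname{dist}(x,\mathbb R\setminus U_n)-1/j$, so $j|p_{n,j}-x|\to\infty$. If $x\notin U_n$, then $j|p_{n,j}-x|\le1$ for each of the infinitely many $j$ with $x\in Q_j$. Hence the set of good numbers is exactly $P$.

For $x\ne x'$, neither of $\Lambda^x,\Lambda^{x'}$ contains the other, as one sees over $z=0$. By Lemmas 3.1–3.3, the minimal closed kernels correspond exactly to the sets $\Lambda^x$ with $x\in P$. Also, $A_p$ has a Hausdorff integration if and only if $P\neq\emptyset$. This proves the last assertion of Theorem A.

**(1)⇔(2).** Choose nonempty open intervals $V_\sigma\subset(0,1)$, indexed by finite sequences $\sigma$, such that the intervals $V_{\sigma k}$, $k\in\mathbb N$, have disjoint closures contained in $V_\sigma$. For a tree $T$ put
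$$U_n=\bigcup\{V_\sigma:\sigma\in T,\ |\sigma|=n\},$$
and let $A_T$ be the resulting $A_p$. Then $\bigcap U_n\ne\emptyset$ exactly when $T$ has an infinite branch.

The interval $Q_j$ lies in at most one $V_\sigma$ with $|\sigma|=n$. It lies in $U_n$ exactly when such a $\sigma$ exists and belongs to $T$. So each $p_{n,j}$ is a locally constant function of $T$, and $T\mapsto A_T$ is continuous.

**(2)⇒(4)⇒(3)** follows from (T3).

**(3)⇒(2).** Let $\mathcal G=\mathcal G(A_T)$, and let $K'\subset T^*\mathcal G$ be a closed kernel. Let $K'_0$ be its part over the zero section $S^1\subset A_T^*$. This is a closed embedded submanifold that projects to $S^1$ by a local diffeomorphism. Its elements annihilate $\ker ds+\ker dt$.

Over $S^1\setminus Z$ the orbits are open, so this sum is the whole tangent space and the covectors vanish. By density, $K'_0$ lies in the zero section of $T^*\mathcal G$. Therefore $\{h\in\mathcal G:0_h\in K'\}$ is a closed kernel in $\mathcal G$. ∎

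**Remark 3.4.** *Every $A_T^*$ has a Hausdorff complete symplectic realization.* To see this, cover $S^1$ by the invariant open sets $O_1=(-1,2)$ and $O_2=S^1\setminus[0,1]$. Over $O_2$, the constant group $\mathbb Z(1,0)$ is admissible.

Over $O_1$, take the group generated by $(1,\delta_za_i(0))$ and $(j,\delta_zw_i(0))$ for $z\in I_i$, and the zero group elsewhere. By (3.1) its nonzero elements have norm at least $\max(n,j)$. The argument of Lemma 3.3 shows that it is admissible.

We obtain Hausdorff integrations $G_1,G_2$ over $O_1,O_2$, and $T^*G_1\sqcup T^*G_2$ is the required realization. Its orthogonal foliation is given by a submersion, so it has a Hausdorff integration. Thus connectedness of the fibres cannot be dropped from Theorem C(1).

## 4. The analytic category: proof of Theorem B

Let $A\to M$ be analytic of rank $r$. An *analytic family of $A$-paths* is an analytic map $a:W\times[0,1]\to A$, with $W$ an analytic manifold, such that each $a(w,\cdot)$ is an $A$-path. Let $\mathcal O(A)$ consist of the functions $F:\mathcal G(A)\to\mathbb R$ for which
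$$w\mapsto F\big([a_m(w,\cdot)]\cdots[a_1(w,\cdot)]\big)$$
is analytic whenever $a_1,\dots,a_m$ are composable analytic families.

For an analytic frame $e=(e_1,\dots,e_r)$ near $x$ and a small $u\in\mathbb R^r$, write $u\cdot e=\sum u_ke_k$. Let $E(u,y)\in\mathcal G(A)$ be the class of the $A$-path that follows the section $u\cdot e$ for time one, starting at $y$. These paths form an analytic family. If $v=u\cdot e(y)$ lies in $\mathfrak g_y$, then $E(u,y)=\exp v$.

The next lemma is the real-analytic counterpart of a theorem of [LSX]. We include a proof.

**Lemma 4.1.** *If $A$ is analytic and integrable, then $\mathcal G=\mathcal G(A)$ is an analytic groupoid, and $\mathcal O(A)$ is its algebra of analytic functions. Smooth morphisms from a source-connected analytic groupoid to an analytic groupoid are analytic if their derivatives are. The same holds for actions.*

*Proof.* Call the right-invariant vector field of a local analytic section *basic*. Call an analytic structure on an open subset of $\mathcal G$ *adapted* if $s$, $t$ and all basic vector fields are analytic for it.

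Near $(0,x)$, the map $E$ is a smooth chart, and this chart is adapted. Indeed, $sE(u,y)=y$, and $tE$ is the time-one flow of $\rho(u\cdot e)$. The right translate of $\partial E/\partial u_k$ to $A$ is the value at $tE(u,y)$ of
$$\int_0^1(\varphi^\tau_{u\cdot e})_*e_k\,d\tau,$$
where $\varphi^\tau_{u\cdot e}$ is the flow of the section $u\cdot e$ on $A$. All these expressions are analytic.

Given a germ of an adapted structure at an arrow $g$, choose a local section $b$ of $s$ through $g$ that is analytic for it. Then $(u,y)\mapsto E(u,tb(y))\,b(y)$ is an analytic chart for this germ, so $b$ determines the germ. The same formula extends the germ to an adapted structure along a neighbourhood of $g$ in its source fibre. That neighbourhood does not depend on the germ. The extension is unique, because flows of basic vector fields are analytic for every adapted structure.

Thus the adapted germs at the points of a source fibre form a covering space of that fibre. The fibre is simply connected. So the germ at $1_x$ for which the unit section is analytic continues uniquely to every point of $s^{-1}(x)$, and basic flows carry the resulting germs to one another.

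Every arrow is the image of a unit under a composition $\Psi$ of basic flows. Hence these germs form an analytic structure, with charts $\Psi\circ E$. The product $\Psi(E(u,t(h)))\,h$ is obtained from $h$ by applying the time-one basic flow of $u\cdot e$ and then $\Psi$. So multiplication is analytic. Inversion is analytic by the implicit function theorem.

The charts $\Psi\circ E$ are products of analytic families of paths. Conversely, an analytic family of paths defines an analytic map to $\mathcal G$, by analytic dependence of solutions of ODEs on parameters. This identifies $\mathcal O(A)$.

Finally, the maps $\Psi\circ E$ are analytic charts on any source-connected analytic groupoid. In these charts, a morphism or an action with analytic derivative is given by flows of analytic vector fields, so it is analytic. ∎

**Necessity.** Let $G$ be a Hausdorff analytic integration. The map $\mathcal G(A)\to G$ is an analytic local diffeomorphism. Compose it with an embedding given by (T5). The coordinate functions of the composite lie in $\mathcal O(A)$, and their differentials have no common kernel. Hence $\mathfrak o_x(A)=0$.

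**Sufficiency.** Assume that $\mathfrak o_x(A)=0$ for all $x$.

*Step 1: $A$ is integrable.* For every analytic function $h$ on $M$ we have $h\circ t\in\mathcal O(A)$. By (T5), these functions detect the directions in $A_x$ outside $\mathfrak g_x$. The hypothesis takes care of the directions in $\mathfrak g_x$. So for each $x$ there is a finite tuple $\Phi_x$ of elements of $\mathcal O(A)$ such that $u\mapsto\Phi_x(E(u,x))$ is an immersion at $0$.

Consequently $(u,y)\mapsto(\Phi_x(E(u,y)),y)$ is injective near $(0,x)$. In that neighbourhood, $E(u,y)=1_y$ forces $u=0$. By (T1), $A$ is integrable, and Lemma 4.1 applies to $\mathcal G=\mathcal G(A)$.

*Step 2: a candidate kernel.* Put
$$N=\{k\in\mathcal G:\ s(k)=t(k),\ \ F(gkh)=F(gh)\text{ for all }F\in\mathcal O(A)\text{ and all composable }g,h\}.$$
This is a wide normal subgroupoid. Let $K$ be the union of the images of all analytic local sections of $s$ with values in $N$. Such sections are stable under products, inverses, and conjugation by analytic local bisections. So $K$ is also a wide normal subgroupoid.

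*Step 3: $K$ is a closed kernel.* Let $k\in\overline K$ and $x=s(k)=t(k)$. For $h\in s^{-1}(x)$, choose a local section $\eta$ of $s$ through $h$. For $k'\in K$ near $k$ we have $\Phi_x(\eta(sk')\,k')=\Phi_x(\eta(sk'))$. Passing to the limit gives
$$\Phi_x(hk)=\Phi_x(h)\qquad\text{for all }h\in s^{-1}(x).$$
The restriction of $\Phi_x$ to $s^{-1}(x)$ is an immersion at $1_x$. By this identity it is also an immersion at $k$, and $\Phi_x(k)=\Phi_x(1_x)$.

Choose $r$ components $\Phi$ of $\Phi_x$ such that $(s,\Phi)$ is an analytic chart on a neighbourhood $V$ of $k$. Define
$$b(y)=(s,\Phi)^{-1}\big(y,\Phi(1_y)\big)$$
on a connected neighbourhood $U$ of $x$, and replace $V$ by $V\cap s^{-1}(U)$. Then $b$ is an analytic section through $k$, and $N\cap V\subset b(U)$.

Since $V$ meets $K$, the section $b$ takes values in $N$ on a nonempty open set $U'\subset U$. The identity theorem gives $tb=\mathrm{id}$ on $U$. Now consider the manifold
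$$\{(g,h):\ s(g)=t(h)\in U\}.$$
It is connected, because it submerses onto $U$ with connected fibres. For $F\in\mathcal O(A)$, the analytic function $F(g\,b(sg)\,h)-F(gh)$ on this manifold vanishes over $U'$. So it vanishes everywhere. (The identity theorem does not require a Hausdorff domain.)

Thus $b(U)\subset N$, and therefore $b(U)\subset K$. We have shown that $k\in K$ and that $K\cap V=b(U)$. So $K$ is a closed analytic kernel, and $\mathcal H(A)=\mathcal G/K$ is a Hausdorff analytic integration.

*Step 4: universality.* An analytic morphism $A\to\operatorname{Lie}(H)$ integrates to an analytic morphism $\phi:\mathcal G\to H$. For $k\in K$ and any analytic function $F$ on $H$, we have $F(\phi(k))=F(\phi(1_{sk}))$. If $H$ is Hausdorff, these functions separate points by (T5). So $\phi(k)$ is a unit, and $\phi$ descends to $\mathcal H(A)$. Uniqueness follows from source-connectedness. ∎

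The definition of $\mathfrak o_x$ is global, but the following two examples show how it can be computed.

**Example 4.2.** Let $\varphi:A\to\operatorname{Lie}(H)$ be analytic, with $H$ Hausdorff and analytic. Pulling back functions from $H$ shows that $\mathfrak o_x(A)\subset\ker\varphi$. In particular, suppose that each nonzero isotropy vector acts nontrivially in some analytic representation of $A$. Then $A$ has a Hausdorff analytic integration.

**Example 4.3** (compare [Co]). Over $\mathbb R^2\ni(b_1,b_2)$ take the bundle of Lie algebras with frame $X,Y,H,E_1$, where $E_1$ is central and
$$[H,X]=4\pi Y,\qquad[H,Y]=-4\pi X,\qquad[X,Y]=b_1H-b_2E_1.$$
On the ray $b_2=\tau b_1$, $b_1>0$, we have $\exp H=\exp\tau E_1$, as in Lemma 3.1. Letting $b\to0$ gives $F(\exp_0\tau E_1)=F(\exp_0H)$ for all $\tau$ and all $F\in\mathcal O(A)$. So $E_1\in\mathfrak o_0(A)$.

## 5. Realizations: proof of Theorem C

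Suppose that a kernel $K\subset\Sigma$ is Lagrangian. For a local section $b$ of $K$, the map $g\mapsto g\,b(sg)$ pulls $\Omega$ back to $\Omega+s^*b^*\Omega=\Omega$. So $\Omega$ descends, and $\Sigma/K$ is a symplectic groupoid.

**Proposition 5.1.** *Let $\mu:S\to M$ be a Hausdorff complete symplectic realization with connected fibres. Every closed kernel $\widetilde K\subset\Sigma\ltimes S$ has the form $\mathrm{pr}_1^{-1}(K)$ for a closed Lagrangian kernel $K\subset\Sigma$.*

*Proof.* A local section of $\widetilde K$ has the form $q\mapsto(\sigma(q),q)$, with $s\sigma=\mu$ and $\sigma(q)q=q$. Pulling back (2.1) along it gives $\omega=\sigma^*\Omega+\omega$. So $\sigma^*\Omega=0$, and $d\sigma$ has rank at most $\dim M$.

Since $s\sigma=\mu$ is a submersion, it follows that $\ker d\sigma=\ker d\mu$. Locally, therefore, $\sigma=b\circ\mu$, where $b$ is a local section of $s$ with $tb=\mathrm{id}$ and $b^*\Omega=0$.

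Consequently, for fixed $g\in\Sigma$, the set $\{q\in\mu^{-1}(sg):(g,q)\in\widetilde K\}$ is open in the fibre. It is also closed, so it is empty or the whole fibre. Thus $\widetilde K=\mathrm{pr}_1^{-1}(K)$ with $K=\mathrm{pr}_1(\widetilde K)$.

The map $\mathrm{pr}_1$ is a surjective submersion. Hence $K$ is a closed embedded submanifold, given locally by the Lagrangian sections $b$. It is a wide normal subgroupoid because $\widetilde K$ is. ∎

**Proof of C(1).** Let $G$ be a Hausdorff symplectic groupoid, which we may take to be source-connected. Then $t:G\to M$ is a complete realization with connected fibres. Its orthogonal foliation is integrated by the Hausdorff groupoid $\{(g,h):s(g)=s(h)\}\rightrightarrows G$.

Conversely, a Hausdorff integration of the orthogonal foliation gives a closed kernel in $\Sigma\ltimes S$, by (T2) and (T4). Proposition 5.1 then gives a Hausdorff symplectic groupoid $\Sigma/K$. ∎

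**Proof of C(2).** The equivalence (a)⇔(b) is Theorem B. The implications (c)⇒(b) and (c)⇒(d) are immediate.

Under either (b) or (d), $\Sigma$ is an analytic groupoid. The form $\Omega$ is analytic too. Indeed, $\Omega^\flat:T\Sigma\to T^*\Sigma$ is a morphism whose derivative is given by the canonical symplectic form on $T^*M$ [BCO], so Lemma 4.1 applies.

*(b)⇒(c).* Write $\mathcal H(T^*M)=\Sigma/K$. Let $K'$ be the set of points of $K$ near which $\Omega|_K$ vanishes identically. It is open in $K$, and it is closed by the identity theorem. Multiplicativity of $\Omega$ shows that Lagrangian local sections of $K$ are stable under products, inverses, and conjugation by local bisections. So $K'$ is a closed analytic Lagrangian kernel, and (c) holds. By universality $K'=K$, so $\mathcal H(T^*M)$ is itself symplectic.

*(d)⇒(c).* The orthogonal foliation is analytic, so its holonomy groupoid is Hausdorff [Wi]. Hence the loops with trivial holonomy form a closed kernel $\widetilde K\subset\Sigma\ltimes S$.

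By Lemma 4.1, $(t,s):\Sigma\ltimes S\to S\times S$ is analytic. It is an immersion, and its composite with a local section of $\widetilde K$ is the diagonal map. So these local sections are analytic. The kernel $K$ of Proposition 5.1 is then analytic, and $\Sigma/K$ is a Hausdorff analytic symplectic groupoid. ∎

## 6. Two counterexamples: proof of Theorem D

### 6.1 A realization without an integration

Let $F\subset TS^3$ be the Reeb foliation, and let $M=F^*$ with its linear Poisson structure. Restriction of covectors, $\mu:T^*S^3\to F^*$, is a symplectic realization whose fibres are affine lines.

Use foliated coordinates $(x,y)$, with $y$ transverse, and conjugate momenta $(\xi,\eta)$. Then $\mu(x,y,\xi,\eta)=(x,y,\xi)$. The field $X_{h\circ\mu}$ projects to $X_h$, and its remaining component $\dot\eta=\pm\partial h/\partial y$ does not depend on $\eta$. So integral curves of $X_h$ lift for as long as they exist, and $\mu$ is complete.

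Let $\mathcal G$ be the monodromy groupoid of $F$. Let $g\in\mathcal G$ be a loop in the torus leaf that is a meridian of one of the two Reeb components. Its displacements into that component are contractible in their leaves, so $g$ is a limit of units. It is a longitude of the other component, so its holonomy is nontrivial.

Suppose that $K\subset T^*\mathcal G$ is a closed kernel. The covector $0_g$ is a limit of units, so it lies in $K$. Take a local section of $K$ through $0_g$, restrict it to the zero section of $F^*$, and project it to $\mathcal G$. The result is a local section $b$ through $g$ with $sb=tb=\mathrm{id}$. This says that $g$ has trivial holonomy, a contradiction. By (T2) and (T3), $M$ has no Hausdorff integration. ∎

### 6.2 An integration without a realization

**The manifold.** Let $B=\mathbb R^2$, with polar coordinates $(r,\vartheta)$. Choose bump functions $\chi_n(r)$ with disjoint compact supports in $(0,\infty)$, such that $\chi_n=1$ on an open interval $R_n\ni1/n$. For sufficiently small $\epsilon_n>0$,
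$$\alpha=\sum_n\epsilon_n\chi_n(r)\,d\vartheta$$
is a smooth 1-form on $B$. Let $U$ be the union of the slit annuli $\{r\in R_n,\ 0<\vartheta<2\pi\}$. On the $n$th of them put $a=\epsilon_n(\vartheta-2\pi)$. Then $a<0$ and $da=\alpha|_U$.

Let $D_n$ be the closed disc of radius $1/n$. We have
$$0\in\overline U,\qquad\partial D_n\subset\overline U,\qquad\int_{\partial D_n}\alpha\neq0.\tag{6.1}$$

Consider the two Poisson manifolds
$$M_1=B\times(0,\infty)\times\mathbb R/2\pi\mathbb Z\ni(b,I,\theta),\qquad\text{with bivector }\partial_I\wedge\partial_\theta,$$
$$M_2=U\times\mathbb R^2\ni(b,w_1,w_2),\qquad\text{with bivector }\partial_{w_1}\wedge\partial_{w_2}.$$
Glue $M_1|_U$ into $M_2$ by the open Poisson embedding $w=\sqrt{2(I-a(b))}\,(\cos\theta,\sin\theta)$. Call the result $M$.

The function $I$ extends to $M$, as $a(b)+|w|^2/2$ on $M_2$. It is positive on $M_1$ and nonpositive on $M_2\setminus M_1$. So it separates any two points that do not lie in a common $M_k$, and $M$ is Hausdorff. The symplectic leaves are the fibres of the submersion $b:M\to B$.

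**A Hausdorff integration.** The 1-forms pulled back from $B$ are central in the cotangent algebroid. Let $C\subset T^*M$ be spanned by $dI-\alpha$ and $d\theta$ on $M_1$, and by $dw_1$ and $dw_2$ on $M_2$. The two definitions agree on the overlap, where $dI-\alpha=d(|w|^2/2)$.

Both frames consist of commuting sections, so $C$ is a subalgebroid. The anchor maps it isomorphically onto $\ker db$. Therefore $T^*M$ is the product of the foliation $\ker db$ with the abelian Lie algebra spanned by $db_1,db_2$. It is integrated by the Hausdorff groupoid $(M\times_BM)\times\mathbb R^2$.

**No Hausdorff complete realization.** Suppose that $\mu:(S,\omega)\to M$ is one, and put $\beta=b\circ\mu$. We identify functions on $M$ with their pullbacks to $S$, and we use the convention $i_{X_h}\omega=dh$.

The Hamiltonian flow of $I$ on $M$ is a rotation, so $X_I$ is complete on $S$. Let $\phi$ be its time-$2\pi$ flow.

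Write $\alpha=\alpha_1db_1+\alpha_2db_2$ and put $Y=\alpha_1X_{b_1}+\alpha_2X_{b_2}$. The fields $X_{b_1},X_{b_2}$ are complete, commute and preserve $\beta$, so $Y$ is complete. Let $\psi$ be its time-$2\pi$ flow. Since $i_Y\omega=\beta^*\alpha$,
$$\phi^*\omega=\omega,\qquad\psi^*\omega=\omega+2\pi\beta^*d\alpha.\tag{6.2}$$

We claim that $\phi=\psi$ on $\beta^{-1}(U)$. There $X_I=Y+X_{|w|^2/2}$, and the two summands commute. The fields $X_{w_1},X_{w_2}$ commute as well. They are complete on $\beta^{-1}(U)$, as one sees by multiplying $w_k$ by a cutoff function of $b$. So they define an action of $\mathbb R^2$.

The time-$2\pi$ flow of $X_{|w|^2/2}=w_1X_{w_1}+w_2X_{w_2}$ moves a point by the element $\int_0^{2\pi}w(\tau)\,d\tau$ of this $\mathbb R^2$. Here $w(\tau)$ is a uniform circular motion about the origin, so the integral is zero. This proves the claim.

Since $S$ is Hausdorff and $\beta$ is an open map, $\phi=\psi$ on $\beta^{-1}(\overline U)$. Let $\sigma$ be a local section of $\beta$ near $0$. By (6.1), the maps $\phi\sigma$ and $\psi\sigma$ agree at $0$ and on $\partial D_n$. For large $n$, both send $D_n$ into a single coordinate ball, on which $\omega$ is exact. Stokes' theorem and (6.2) give
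$$0=\int_{D_n}\big((\psi\sigma)^*\omega-(\phi\sigma)^*\omega\big)=2\pi\int_{D_n}d\alpha=2\pi\int_{\partial D_n}\alpha .$$
This contradicts (6.1). By (T4), $M$ has no Hausdorff symplectic groupoid either. ∎
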